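\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bE}{\boldsymbol E}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\eG}{\mathcal G}
\newcommand{\eS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\tP}{\widetilde P}
\newcommand{\tp}{\tilde p}
\newcommand{\tl}{\tilde\ell}
\newcommand{\thh}{\tilde h}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\tr}{tr}
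\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[White noise and the fundamental group]{Smoothed white noise and the number of generators of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We smooth the white noise of a closed Riemannian $n$-manifold with the square root of the heat kernel and study the metrics induced by the resulting random functions. If the Ricci curvature is nonnegative, these metrics decrease with the smoothing time and, at most times, are close to orthogonal projections. By comparing a manifold with its abelian coverings we deduce that its fundamental group is generated by at most $(1+o(1))\,n\log_2n$ elements. This is optimal up to the logarithm. The best earlier bounds known to us are $n^{n^{20n}}$ for nonnegative Ricci curvature, and exponential in $n$ for nonnegative sectional curvature.
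\end{abstract}

\maketitle
\tableofcontents

\section{Overview}

\subsection{The setup}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\geq2$, scaled to have volume $1$, and
\[
\Ric_g\geq0.\tag{$\ast$}
\]
Bochner's method gives $\dim H_1(M;\bR)\leq n$. Harmonic forms do not detect torsion, and much less is known about the size of $\pi_1(M)$ itself. Let $\eG(n)$ be the least number such that the fundamental group of every such $M$ has a generating set with at most $\eG(n)$ elements. The flat torus shows that $\eG(n)\geq n$, and a theorem of Kapovitch and Wilking \cite{KW} shows that $\eG(n)<\infty$. We address two questions.

\begin{enumerate}
\item How fast does $\eG(n)$ grow? In particular, is it bounded by a polynomial?
\item How large can the first homology of $M$ be with finite coefficients?
\end{enumerate}

Our tool is a family of Gaussian random functions. Let $p_t(x,y)$ be the heat kernel of $M$, let $(\Psi_k)$ be an orthonormal basis of Laplace eigenfunctions, and let $(X_k)$ be independent standard Gaussian variables. For $t>0$ set
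\[
\bu^t(x)=\sum_kX_k\int_M\sqrt{p_t(x,y)}\,\Psi_k(y)\,dy .
\]
This is white noise, smoothed at the length scale $\sqrt t$. The covariance of its differential defines the \emph{induced metric}
\begin{equation}\label{eq:h}
h_t(x):=8t\,\bE\bigl(d\bu^t(x)\otimes d\bu^t(x)\bigr)
=2t\int_M d_x\log p_t\otimes d_x\log p_t\;p_t(x,y)\,dy .
\end{equation}
We use $g$ to regard $h_t(x)$ as a nonnegative symmetric endomorphism of $T_xM$, so that $g$ itself corresponds to $1$. One should think of $\tr h_t(x)$ as the dimension of $M$ seen from $x$ at the scale $\sqrt t$.

\subsection{Statements of the main results}
The letter $C$ always denotes an absolute constant. We begin with the second question.

\begin{theorem}\label{th:ab}
Let $q\geq2$ be an integer, and let $\tM\to M$ be a connected finite Galois covering whose deck group $\Gamma$ is abelian and annihilated by $q$. Then
\[
|\Gamma|\leq\bigl(Cnq\log(nq)\bigr)^n .
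\]
\end{theorem}

For the torus one can have $|\Gamma|=q^n$. Taking $\Gamma=H_1(M;\bF_q)$ we obtain the following.

\begin{corollary}\label{cor:b1}
For every prime $q$,
\[
\dim H_1(M;\bF_q)\leq n+n\,\frac{\log\bigl(Cn\log(nq)\bigr)}{\log q}.
\]
\end{corollary}

The next theorem answers the first question: $\eG(n)=n^{1+o(1)}$.

\begin{theorem}[\textbf{Number of generators}]\label{th:gen}
Every subgroup of $\pi_1(M)$ is generated by at most
\[
n\log_2(Cn\log n)
\]
elements. The same bound holds for every complete connected $n$-manifold of nonnegative sectional curvature.
\end{theorem}

These results rest on three properties of the induced metrics.

\begin{theorem}[\textbf{The induced metrics at all scales}]\label{th:metric}
\leavevmode

\noindent(a) For every $x\in M$ we have $0\leq h_t(x)\leq1$. The map $t\mapsto h_t(x)$ is nonincreasing, and $h_t(x)\to1$ as $t\searrow0$.

\noindent(b) At most scales $h_t$ is almost a projection:
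\[
\int_0^\infty\!\!\int_M\tr\bigl(h_t-h_t^2\bigr)\,dx\,\frac{dt}t\leq34n .
\]

\noindent(c) At most scales $h_t$ determines the Hessian of $\log p_t$:
\[
\int_0^\infty\!\!\int_M\!\int_M\bigl|\,2t\nabla_y^2\log p_t(x,y)+h_t(y)\,\bigr|^2p_t(x,y)\,dx\,dy\,\frac{dt}t\leq35n .
\]
\end{theorem}

Here is how Theorem \ref{th:metric} leads to Theorem \ref{th:ab}. If $\thh_t$ is the induced metric of the covering, then
\[
\log|\Gamma|=\int_0^\infty\!\!\int_M\tr(\thh_t-h_t)\,dx\,\frac{dt}{2t}.
\]
So the order of $\Gamma$ is measured by the directions that are visible in $\tM$ but no longer visible in $M$. We show that, because $\Gamma$ is annihilated by $q$, most such directions were still visible in $M$ at a length scale about $nq$ times smaller. By monotonicity each of the $n$ directions disappears only once. It therefore contributes about $\log(nq)$.

\subsection{Some perspective}
For nonnegative sectional curvature, Gromov's short basis argument \cite{Gr1} bounds the number of generators by an exponential function of $n$. It uses Toponogov's theorem and does not apply under $(\ast)$. Kapovitch and Wilking \cite{KW} obtained a bound under a lower Ricci bound by a contradiction argument based on Cheeger--Colding theory, which gives no explicit constant. G.~Xu \cite{Xu} made this effective for nonnegative Ricci curvature, with the bound $n^{n^{20n}}$. We know of no earlier polynomial bound, even for nonnegative sectional curvature.

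The metric $h_t$ is a variant of one studied by Nicolaescu \cite{N}. He smooths white noise with a function of the Laplacian, forms the metric induced by the resulting random function in the sense of Adler and Taylor \cite{AT}, and shows that this metric, together with the statistics of Hessians, recovers the geometry of $M$ in the white noise limit. His construction extends that of B\'erard, Besson and Gallot \cite{BBG}. We follow the induced metric through all scales, away from the limit, and we smooth with $\sqrt{p_t}$. In Euclidean space this is his construction with a Gaussian weight. On a curved manifold it makes $h_t$ a multiple of the Fisher metric of the heat kernel, for which sharp inequalities are available.

Those inequalities are the local Poincar\'e and logarithmic Sobolev inequalities of Bakry and Ledoux \cite{BGL}. Their use for heat kernel measures, and the study of the entropy of such measures, follow Ni \cite{Ni}, Hein and Naber \cite{HN}, and Bamler \cite{Bam}. Deriving the decay of Fisher information from a Poincar\'e inequality is familiar from the central limit theorem \cite{JB}, and we claim no novelty for Theorem \ref{th:metric}(a). Averaging over the base point plays for us the role that the choice of a generic base point plays in \cite{KW}.

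We point out the limits of our results. Gromov \cite{Gr2} suggested that the torus has the largest Betti numbers among nonnegatively curved manifolds. In degree one this predicts $\dim H_1(M;\bF_q)\leq n$. We do not prove this, and we do not know whether the logarithm in Theorem \ref{th:gen} can be removed. Unlike \cite{KW,Xu}, we do not treat open manifolds of nonnegative Ricci curvature. Finally, the deduction of Theorem \ref{th:gen} from Corollary \ref{cor:b1} uses a theorem of Guralnick and Lucchini that depends on the classification of finite simple groups. The other results do not use it.

\subsection{The organization of the paper}
Section \ref{s:proofs} contains the proofs, starting with that of Theorem \ref{th:metric}. Section \ref{s:ex} tests the results on examples. Appendix \ref{s:heat} states the facts about the heat kernel that we use and derives two moment bounds from them. Appendix \ref{s:small} proves an elementary estimate for the set where a function is small compared with its gradient.

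\subsection{Notations}
\begin{enumerate}
\item $\Delta=\operatorname{div}\nabla$, $P_t=e^{t\Delta}$ and $\ell_t=\log p_t$.
\item $\bE_{x,t}$, $\Var_{x,t}$ and $\Ent_{x,t}$ are the expectation, variance and entropy for the probability measure $p_t(x,y)\,dy$. Here $\Ent(u)=\bE(u\log u)-\bE(u)\log\bE(u)$.
\item Tensors and linear maps carry the Hilbert--Schmidt inner product and norm. For a linear map $W$ and a symmetric endomorphism $Q\geq0$ of its domain, we set $|W|_Q^2:=\tr(WQW^*)$.
\item A tilde marks objects attached to the covering $\tM$ with the pulled back metric. Tensors on $M$ are identified with $\Gamma$-invariant tensors on $\tM$.
\item The value of $C$ may change from line to line.
\end{enumerate}

\section{Proofs}\label{s:proofs}

\subsection{A Cram\'er--Rao type inequality}
Consider the $T_xM$-valued function
\[
\phi^x_t(y):=\nabla_x\ell_t(x,y).
\]
Differentiating under the integral sign we get
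\begin{equation}\label{eq:score}
\bE_{x,t}(\phi^x_t)=0,\qquad dP_tu(x)=\bE_{x,t}(u\otimes\phi^x_t),\qquad
h_t(x)=2t\,\bE_{x,t}(\phi^x_t\otimes\phi^x_t).
\end{equation}
We first check that $h_t\leq1$. If $v\in T_xM$ is a unit vector and $u=\lan\phi^x_t,v\ran$, then $\bE_{x,t}(u^2)=dP_tu(x)(v)$. The left inequality in \eqref{eq:poin} gives $2t\,\bE_{x,t}(u^2)^2\leq\bE_{x,t}(u^2)$, that is, $\lan h_tv,v\ran\leq1$.

The following lemma says that a function which is almost linear at the scale $\sqrt\tau$ has its gradient almost fixed by $h_\tau$. It holds on $\tM$ as well.

\begin{lemma}\label{lem:CR}
Let $u$ be a smooth map from $M$ to a Euclidean space $F$, let $z\in M$ and $\tau>0$, and set $B=dP_\tau u(z)$. For every linear map $W:T_zM\to F$,
\[
\frac1{2\tau}\bE_{z,\tau}\bigl|u-P_\tau u(z)-2\tau W\phi^z_\tau\bigr|^2+|W|^2_{1-h_\tau(z)}
\leq|W-B|^2+P_\tau|du|^2(z)-|B|^2 .
\]
\end{lemma}

\begin{proof}
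By \eqref{eq:score} the first term equals
\[
\frac1{2\tau}\Var_{z,\tau}(u)-2\lan B,W\ran+|W|^2_{h_\tau(z)}.
\]
So the left-hand side is $\frac1{2\tau}\Var_{z,\tau}(u)+|W-B|^2-|B|^2$. Now apply the right inequality in \eqref{eq:poin}.
\end{proof}

\subsection{Proof of Theorem \ref{th:metric}}
(a) We have already seen that $0\leq h_t\leq1$. Taking $W=B$ in Lemma \ref{lem:CR} and letting $\tau\searrow0$ shows that $|du(z)|^2_{1-h_\tau(z)}\to0$ for every $u$. Hence $h_\tau(z)\to1$.

To prove monotonicity, fix $x$ and $t$. For $0\leq s\leq t$ set
\[
\xi_s:=P_{t-s}(2t\phi^x_t):M\to T_xM,\qquad B_s:=d\xi_s,\qquad
\Theta(s):=P_s(B_sB_s^*)(x).
\]
Thus $\Theta(s)$ is a symmetric endomorphism of $T_xM$. Write $\vartheta=\tr\Theta$. Applying \eqref{eq:boch} and \eqref{eq:poin} to the components of $\xi_t$, we see that $\Theta$ is nondecreasing and
\begin{equation}\label{eq:theta}
\vartheta'(s)\geq2P_s|\nabla^2\xi_s|^2(x),\qquad
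\frac1t\int_0^t\Theta(s)\,ds=h_t(x).
\end{equation}
For $v\in T_xM$, both $p=p_t(x,\cdot)$ and $a=d_xp_t(v)$ solve the heat equation in $y$. Therefore $(\partial_t-\Delta)(a^2/p)=-2p|\nabla(a/p)|^2$. Integrating over $y$ gives $\partial_t\bigl(h_t/2t\bigr)=-\Theta(t)/2t^2$, so that
\begin{equation}\label{eq:mono}
-t\,\partial_th_t(x)=\Theta(t)-h_t(x)=\frac1t\int_0^ts\,\Theta'(s)\,ds\geq0 .
\end{equation}
This proves (a).

Let $\delta=\delta(x,t)$ be the trace of \eqref{eq:mono}, and set
\[
D(t):=\int_M\tr h_t,\qquad \bar\delta(t):=\int_M\delta(x,t)\,dx=-tD'(t),\qquad
b(t):=\int_M\tr(h_t-h_t^2).
\]
Since $D$ is nonincreasing with values in $[0,n]$, for $0<\lambda<1$ we have
\begin{equation}\label{eq:tel}
\int_0^\infty\bar\delta(t)\,\frac{dt}t\leq n,\qquad
\int_0^\infty\bigl(D(\lambda t)-D(t)\bigr)\frac{dt}t\leq n\log\frac1\lambda .
\end{equation}

\medskip
\noindent(b) We use $\xi_t$, which is attached to the point $x$, as a test function at other points $z$. Keep $x$ and $t$ fixed, take $s\in[t/2,t)$, and put $\tau=t-s$. From \eqref{eq:mono},
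\begin{equation}\label{eq:vth}
\vartheta(t)=\tr h_t(x)+\delta,\qquad \vartheta(t)-\vartheta(s)\leq2\delta .
\end{equation}

We first show that the singular values of $B_s$ rarely exceed $1$ by much. Let $S:=(B_sB_s^*)^{1/2}$, a function on $M$ with values in the symmetric endomorphisms of $T_xM$, and let $\bar S:=P_sS(x)$. The Araki--Yamagami inequality \cite{AY} states that
\[
\bigl|(A_1A_1^*)^{1/2}-(A_2A_2^*)^{1/2}\bigr|\leq\sqrt2\,|A_1-A_2|
\]
for any two matrices. Using it in parallel frames along geodesics, we find that $S$ is Lipschitz and $|\nabla S|^2\leq2|\nabla^2\xi_s|^2$ almost everywhere. By \eqref{eq:poin} and \eqref{eq:theta},
\begin{equation}\label{eq:varS}
\vartheta(s)-|\bar S|^2=P_s|S-\bar S|^2(x)\leq2s\vartheta'(s).
\end{equation}
Moreover $\bar S^2\leq\Theta(s)\leq\Theta(t)\leq1+\bigl(\Theta(t)-h_t(x)\bigr)$, and the last bracket is nonnegative with trace $\delta$. Hence the positive part of $\bar S^2-1$ has trace at most $\delta$. Let $S_0$ be obtained from $\bar S$ by replacing each eigenvalue larger than $1$ by $1$. Then $|\bar S-S_0|^2\leq\delta$ and $|S_0|^2\geq|\bar S|^2-\delta$. With \eqref{eq:vth} and \eqref{eq:varS} this gives
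\begin{equation}\label{eq:S0}
P_s|S-S_0|^2(x)\leq\delta+2s\vartheta'(s),\qquad
|S_0|^2\geq\tr h_t(x)-2\delta-2s\vartheta'(s).
\end{equation}

Now fix $z\in M$ and write $B_s(z)=S(z)O$, where $O:T_zM\to T_xM$ is an isometry. Put $W=S_0O$, $R=W^*W$ and $h=h_\tau(z)$. Since $0\leq R\leq1$, we have $\tr h^2+\tr R-2\lan R,h\ran\geq|h-R|^2\geq0$. Equivalently,
\[
\tr(h-h^2)\leq\tr h-|S_0|^2+2|W|^2_{1-h}.
\]
Lemma \ref{lem:CR} with $u=\xi_t$ bounds the last term:
\[
|W|^2_{1-h}\leq|S(z)-S_0|^2+P_\tau|B_t|^2(z)-|B_s(z)|^2 .
\]
Combine the last two inequalities and integrate in $z$ against $p_s(x,z)$. By \eqref{eq:vth} and \eqref{eq:S0},
\[
P_s\tr(h_\tau-h_\tau^2)(x)\leq P_s\tr h_\tau(x)-\tr h_t(x)+8\delta+6s\vartheta'(s).
\]
Integrate over $x$, using that $P_s$ preserves integrals, and average over $s\in[t/2,3t/4]$. By \eqref{eq:mono} the average of $s\vartheta'(s)$ is at most $4\delta$. We obtain
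\[
\frac4t\int_{t/4}^{t/2}b(\tau)\,d\tau\leq D(t/4)-D(t)+32\,\bar\delta(t).
\]
Finally integrate against $dt/t$. The left-hand side becomes $\int_0^\infty b(\tau)\,d\tau/\tau$. By \eqref{eq:tel} the right-hand side is at most $(32+\log4)n\leq34n$.

\medskip
\noindent(c) Set $A(x,y)=-2t\nabla^2_y\ell_t(x,y)$. Since $\int_M\nabla_y^2p_t(x,y)\,dx=0$, the mean of $A(\cdot,y)$ with respect to $p_t(x,y)\,dx$ is $h_t(y)$. By the symmetry of $p_t$ we have $\iint p_t|\nabla_y\ell_t|^2=D(t)/2t$. So \eqref{eq:diss} and $(\ast)$ give
\[
\iint p_t|A|^2\leq-2t^2\frac d{dt}\Bigl(\frac{D(t)}{2t}\Bigr)=D(t)+\bar\delta(t).
\]
Therefore
\[
\iint p_t|A-h_t(y)|^2=\iint p_t|A|^2-\int_M\tr h_t^2\leq b(t)+\bar\delta(t),
\]
and (c) follows from (b) and \eqref{eq:tel}.\qed

\subsection{The induced metrics of a covering}\label{ss:cov}
Let $\tM\to M$ be a connected finite Galois covering with deck group $\Gamma\neq1$, and set
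\[
\eS:=\log|\Gamma|\geq\log2 .
\]
The manifold $\tM$ is closed and satisfies $(\ast)$. Its induced metric $\thh_t$ is $\Gamma$-invariant, and $0\leq\thh_t\leq1$, because the proof of this bound did not use the normalization of the volume.

Fix $x\in M$ and a lift $\tilde x$. In this subsection $p_t$, $\tp_t$ stand for the functions $p_t(x,\cdot)$, $\tp_t(\tilde x,\cdot)$ on $\tM$, and all spatial derivatives act on the second variable. Define
\[
f_t:=\tl_t-\ell_t,\qquad w_t:=e^{f_t/2}=\sqrt{\tp_t/p_t}.
\]
Since $p_t$ is the sum of $\tp_t$ over the fibers, $w_t^2$ is a probability distribution on each fiber. For a tensor field $F$ on $\tM$, let $[F]$ be the tensor field on $M$ obtained by averaging $F$ over the fibers with these weights. Differentiating the identity $[1]=1$ twice gives
\begin{equation}\label{eq:G}
[df]=0,\qquad[\nabla^2f]=-G,\qquad\text{where }G:=[df\otimes df].
\end{equation}

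For a tensor field $F$ on $\tM$ that depends on $x$ we write
\[
\|F\|_t^2:=\int_M\int_{\tM}|F|^2\,p_t\,dy\,dx .
\]
None of the norms below depends on the choice of $\tilde x$. We set
\[
E(t):=4\|dw_t\|_t^2=\int_M\int_Mp_t\tr G\,dy\,dx .
\]

\begin{proposition}\label{prop:ent}
For every $y\in M$,
\begin{equation}\label{eq:Gh}
\int_Mp_t(x,y)\,G(y)\,dx=\frac{\thh_t(y)-h_t(y)}{2t}.
\end{equation}
In particular $\thh_t\geq h_t$ and $tE(t)\leq n/2$. Moreover
\begin{equation}\label{eq:ent}
\eS=\int_0^\infty E(t)\,dt=\int_0^\infty\!\!\int_M\tr(\thh_t-h_t)\,\frac{dt}{2t}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:G} we have $G=[d\tl\otimes d\tl]-d\ell\otimes d\ell$. Since $\tp_t(\tilde x,\gamma\tilde y)=\tp_t(\gamma^{-1}\tilde x,\tilde y)$, summing over the fiber of $y$ and integrating over $x\in M$ amounts to fixing one lift $\tilde y$ and integrating over $\tilde x\in\tM$. So \eqref{eq:Gh} follows from \eqref{eq:h} and the symmetry of the heat kernels.

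Let $\sigma(t)=-\int_{\tM}\tp_tf_t=-\int_{\tM}\tp_t\tl_t+\int_Mp_t\ell_t$. By \eqref{eq:diss} and \eqref{eq:G}, $\sigma'(t)=\int_Mp_t\tr G$. The number $\sigma(t)$ is the average, with respect to $p_t$, of the Shannon entropy of the distribution $w_t^2$ on a fiber. As $t\to\infty$ these distributions become uniform, so $\sigma(t)\to\eS$. As $t\searrow0$ the measure $\tp_t$ concentrates on a ball that meets each fiber at most once, so $\sigma(t)\to0$. Hence $\int_0^\infty\int_Mp_t\tr G\,dy\,dt=\eS$ for each $x$. Integrating over $x$ gives \eqref{eq:ent}.
\end{proof}

Next we show that, on average, $w_t$ varies on length scales not much smaller than $\sqrt{t/n}$. Define
\[
K(t):=\bigl\|\nabla^2w_t\bigr\|_t+\bigl\||d\ell_t|\,dw_t\bigr\|_t+\bigl\||dw_t|^2/w_t\bigr\|_t .
\]

\begin{proposition}\label{prop:K}
We have $\displaystyle\int_0^\infty tK(t)^2\,dt\leq Cn\eS$.
\end{proposition}

\begin{proof}
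Subtract the second formula in \eqref{eq:diss} for $M$ from the same formula for $\tM$. By \eqref{eq:G},
\[
E'(t)=-2\iint p_t\Bigl([\,|\nabla^2f|^2]-2\lan\nabla^2\ell,G\ran+\lan\Ric,G\ran\Bigr)dy\,dx .
\]
Put $Z=\nabla^2\ell+h_t(y)/2t$. Since $h_t$ and $G$ are nonnegative, $\lan\nabla^2\ell,G\ran\leq|Z||G|$. By \eqref{eq:G} and Jensen's inequality, $|G|^2\leq[\,|\nabla^2f|^2]$. Using $4|Z||G|\leq4|Z|^2+|G|^2$ and $(\ast)$, we get
\[
\|w\nabla^2f\|_t^2\leq-E'(t)+4\iint p_t|Z|^2 .
\]
Multiply by $t$ and integrate. For $0<t_0<t_1$, Proposition \ref{prop:ent} gives
\[
-\int_{t_0}^{t_1}tE'\,dt\leq t_0E(t_0)+\int_{t_0}^{t_1}E\,dt\leq\frac n2+\eS .
\]
Together with Theorem \ref{th:metric}(c) this yields
\begin{equation}\label{eq:hessf}
\int_0^\infty t\,\|w\nabla^2f\|_t^2\,dt\leq\eS+36n .
\end{equation}

Let $\Lambda$ be either $|d\ell|$ or $|d\tl|$. Lemma \ref{lem:exp}, applied on $M$ or on $\tM$, gives $\int_{\tM}\tp_te^{t\Lambda^2/4}\leq e^n$. For any probability measure one has the entropy inequality
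\[
\bE(\zeta^2F)\leq\Ent(\zeta^2)+\bE(\zeta^2)\log\bE(e^F).
\]
We use it for the measure $\tp_t$, with $F=t\Lambda^2/4$ and $\zeta=|df|$. We bound $\Ent(\zeta^2)$ by \eqref{eq:lsi}, noting that $|\nabla\zeta|\leq|\nabla^2f|$. After integrating over $x$ we obtain
\begin{equation}\label{eq:Lam}
\bigl\|w\,|df|\,\Lambda\bigr\|_t^2\leq16\|w\nabla^2f\|_t^2+\frac{4n}tE(t).
\end{equation}
Since $|df|\leq|d\ell|+|d\tl|$, four times the right-hand side bounds $\|w|df|^2\|_t^2$. Finally,
\[
dw=\tfrac12w\,df,\qquad\nabla^2w=w\bigl(\tfrac12\nabla^2f+\tfrac14df\otimes df\bigr).
\]
Hence $K(t)^2\leq C\bigl(\|w\nabla^2f\|_t^2+nE(t)/t\bigr)$. The proposition follows from \eqref{eq:ent}, \eqref{eq:hessf} and $\eS\geq\log2$.
\end{proof}

\subsection{The role of the exponent}
From now on $\Gamma$ is abelian and annihilated by $q$. For $\eta>0$ and a smooth complex function $u$, set
\[
\Phi_\eta[u]:=\frac{\eta^2|du|^4}{\eta^2|du|^2+|u|^2},
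\]
with the value $0$ where $u$ and $du$ both vanish. This is comparable to $|du|^2$ where $|u|\leq\eta|du|$, and much smaller where $|u|\gg\eta|du|$.

If $u$ transforms under a character of $\Gamma$, its values on a fiber are either equal or at least $4|u|/q$ apart. So, away from the zeros of $u$, short loops in $M$ do not change $u$, and the direction $du$ can be seen from $M$. The next lemma makes this precise.

\begin{lemma}\label{lem:tors}
Let $\chi$ be a character of $\Gamma$ and let $u:\tM\to\bC$ be smooth, with $u\circ\gamma=\chi(\gamma)u$ for all $\gamma\in\Gamma$. Let $\tau>0$, $U=\tP_\tau u$ and $\eta=q\sqrt\tau$. Then, pointwise on $\tM$,
\[
|dU|^2_{1-h_\tau}\leq3\bigl(\tP_\tau|du|^2-|dU|^2\bigr)+C\,\Phi_\eta[U].
\]
\end{lemma}

\begin{proof}
Fix $z\in\tM$. Put $m=U(z)$, $W=dU(z)$ and $e=\tP_\tau|du|^2(z)-|W|^2$. Write
\[
u=m+\zeta+r,\qquad\zeta:=2\tau W\tilde\phi^z_\tau .
\]
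Let $Y$ be a random point with law $\tp_\tau(z,\cdot)$. Lemma \ref{lem:CR} on $\tM$, with $F=\bC$, gives
\begin{equation}\label{eq:r}
\bE|r(Y)|^2\leq2\tau e,\qquad|W|^2_{1-\thh_\tau}\leq e .
\end{equation}

Let $Y'$ be a second random point in the fiber of $Y$. We choose it so that, given this fiber, $Y$ and $Y'$ are independent and identically distributed. Then $Y'$ has the same law as $Y$. The conditional expectation of $\tilde\phi^z_\tau(Y)$ given the fiber is the corresponding function $\phi_\tau$ of $M$, because $p_\tau$ is the fiber sum of $\tp_\tau$. Hence
\begin{equation}\label{eq:two}
\bE|\zeta(Y)-\zeta(Y')|^2=4\tau\,|W|^2_{\thh_\tau-h_\tau}.
\end{equation}

Write $Y'=\gamma Y$, and set $\alpha=|\zeta(Y)|+|\zeta(Y')|$ and $\beta=|r(Y)|+|r(Y')|$. If $\chi(\gamma)=1$, then $u(Y)=u(Y')$, so $|\zeta(Y)-\zeta(Y')|\leq\beta$. The same bound is clear if $\alpha\leq\beta$. In the remaining case $\beta<\alpha$ and $|\chi(\gamma)-1|\geq2\sin(\pi/q)\geq4/q$. The relation $u(Y')=\chi(\gamma)u(Y)$ then gives $4|m|/q\leq\alpha+\beta\leq2\alpha$. So in all cases
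\[
|\zeta(Y)-\zeta(Y')|^2\leq\beta^2+\alpha^2\,\mathbf 1_{\{|m|\leq q\alpha\}}.
\]
By \eqref{eq:r}, $\bE(\beta^2)\leq8\tau e$. Lemma \ref{lem:four}, applied to the real and imaginary parts of $W$, gives $\bE(\alpha^4)\leq C\tau^2|W|^4$. Therefore
\[
\bE\bigl(\alpha^2\mathbf 1_{\{|m|\leq q\alpha\}}\bigr)
\leq C\tau\min\Bigl(|W|^2,\frac{q^2\tau|W|^4}{|m|^2}\Bigr)\leq C\tau\,\Phi_\eta[U](z).
\]
By \eqref{eq:two}, $|W|^2_{\thh_\tau-h_\tau}\leq2e+C\Phi_\eta[U](z)$. Add the second inequality in \eqref{eq:r}.
\end{proof}

\begin{proposition}\label{prop:key}
There is an absolute constant $C_0\geq1$ such that, for $0<\ve\leq1/n$,
\[
\int_0^\infty\!\!\int_M\bigl\lan\thh_s-h_s,\;1-h_{\ve^2s}\bigr\ran\,\frac{ds}{2s}\leq C_0\,\ve nq\,\eS .
\]
\end{proposition}

\begin{proof}
We use the notation of \S\ref{ss:cov}. For $s>0$ put
\[
\tau=\ve^2s,\qquad t=s+\tau,\qquad\eta=q\sqrt\tau,\qquad Q=1-h_\tau,\qquad U=\tP_\tau w_t .
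\]
Let $\|\cdot\|_{s,Q}$ be the seminorm obtained from $\|\cdot\|_s$ by using $|\cdot|_Q$ in place of $|\cdot|$. Since $0\leq Q\leq1$, it is at most $\|\cdot\|_s$. By \eqref{eq:Gh},
\begin{equation}\label{eq:lhs}
\frac1{2s}\int_M\lan\thh_s-h_s,Q\ran=4\|dw_s\|^2_{s,Q}.
\end{equation}

\smallskip
\noindent\textbf{Step 1. $U$ is close to $w_s$.} Both $p$ and $\tp=pw^2$ solve the heat equation on $\tM$. Hence
\[
(\partial_t+\Delta)w=2\Delta w+2\lan d\ell,dw\ran+|dw|^2/w ,
\]
and the norm of this function at time $s+r$ is at most $C\sqrt n\,K(s+r)$. We have
\[
U-w_s=\int_0^\tau\tP_r\bigl((\partial_t+\Delta)w\bigr)_{s+r}\,dr .
\]
Also $\int_{\tM}p_s\tP_rF=\int_{\tM}p_{s+r}F$ for every function $F$. By Jensen's inequality and \eqref{eq:poin}, this implies
\[
\|\tP_rF\|_s\leq\|F\|_{s+r},\qquad\|d\tP_rF\|_s\leq(2r)^{-1/2}\|F\|_{s+r}.
\]
Therefore
\begin{equation}\label{eq:close}
\tau^{-1/2}\|U-w_s\|_s+\|dU-dw_s\|_s\leq CL(s),\qquad
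L(s):=\sqrt n\int_0^\tau\frac{K(s+r)}{\sqrt r}\,dr .
\end{equation}
Substituting $r=\rho s$, and using Minkowski's inequality and Proposition \ref{prop:K}, we get
\begin{equation}\label{eq:L}
\int_0^\infty L(s)^2ds\leq n\Bigl(\int_0^{\ve^2}\frac{d\rho}{\sqrt\rho}\Bigr)^2\int_0^\infty sK(s)^2ds\leq C\ve^2n^2\eS .
\end{equation}

\smallskip
\noindent\textbf{Step 2. Decomposition into characters.} For a function $F$ on $\tM$ and a character $\chi$, let
\[
F_\chi=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\overline{\chi(\gamma)}\,F\circ\gamma .
\]
These projections commute with $\tP_\tau$. They are mutually orthogonal for every $\Gamma$-invariant Hermitian form. This applies to the integrals against $p_s$ of $|F|^2$, $|dF|^2$, $|dF|_Q^2$, $|\nabla^2F|^2$ and $|d\ell_s|^2|dF|^2$.

Apply Lemma \ref{lem:tors} to $u=(w_t)_\chi$, sum over $\chi$, and integrate against $p_s\,dy\,dx$. We obtain
\begin{equation}\label{eq:sum}
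\|dU\|^2_{s,Q}\leq3\bigl(\|dw_t\|_t^2-\|dU\|_s^2\bigr)+C\sum_\chi\int_M\int_{\tM}\Phi_\eta[U_\chi]\,p_s\,dy\,dx .
\end{equation}
By \eqref{eq:close},
\[
\|dw_t\|_t^2-\|dU\|_s^2\leq\tfrac14\bigl(E(t)-E(s)\bigr)+C\sqrt{E(s)}\,L(s).
\]
By Lemma \ref{lem:small}(a), \eqref{eq:close} and $\eta^2\geq\tau$, replacing $U_\chi$ by $(w_s)_\chi$ in the last sum of \eqref{eq:sum} costs a constant factor and an additive term $CL(s)^2$. By Lemma \ref{lem:small}(b) and the Cauchy--Schwarz inequality,
\[
\sum_\chi\int_M\int_{\tM}\Phi_\eta[(w_s)_\chi]\,p_s\,dy\,dx\leq C\eta\sqrt{nE(s)}\,K(s).
\]
Finally $\|dw_s\|^2_{s,Q}\leq2\|dU\|^2_{s,Q}+CL(s)^2$. Altogether,
\begin{equation}\label{eq:ptw}
\begin{split}
4\|dw_s\|^2_{s,Q}\leq{}&6\bigl(E((1+\ve^2)s)-E(s)\bigr)\\
&+C\Bigl(\sqrt{E(s)}\,L(s)+L(s)^2+\ve q\sqrt{nE(s)}\,\sqrt s\,K(s)\Bigr).
\end{split}
\end{equation}

\smallskip
\noindent\textbf{Step 3. Integration over $s$.} By \eqref{eq:ent}, the first term on the right of \eqref{eq:ptw} has integral $6\eS\bigl((1+\ve^2)^{-1}-1\bigr)\leq0$. By the Cauchy--Schwarz inequality, \eqref{eq:ent}, \eqref{eq:L} and Proposition \ref{prop:K}, the other three terms have integrals at most $C\ve n\eS$, $C\ve^2n^2\eS$ and $C\ve nq\eS$. Since $\ve n\leq1$, the proposition follows from \eqref{eq:lhs}.
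\end{proof}

\subsection{Proof of Theorem \ref{th:ab} and Corollary \ref{cor:b1}}
We may assume that $\Gamma\neq1$. Let $0<\ve\leq1/n$ and $\tau=\ve^2s$. Using $\thh_s\leq1$ and $0\leq h_s\leq h_\tau$, we get
\[
\lan\thh_s-h_s,h_\tau\ran\leq\lan1-h_s,h_\tau\ran\leq\tr(h_\tau-h_s)+\tr(h_s-h_s^2).
\]
By \eqref{eq:tel} and Theorem \ref{th:metric}(b),
\[
\int_0^\infty\!\!\int_M\lan\thh_s-h_s,h_{\ve^2s}\ran\,\frac{ds}{2s}\leq n\log\frac1\ve+17n .
\]
Add the inequality of Proposition \ref{prop:key}. By \eqref{eq:ent} the left-hand sides add up to $\eS$, so
\[
(1-C_0\ve nq)\,\eS\leq n\log\frac1\ve+17n .
\]
Choose $\ve=\bigl(2C_0nq\log(nq)\bigr)^{-1}$. Since $\log(nq)>1$, we obtain
\[
\eS\leq n\Bigl(1+\frac1{\log(nq)}\Bigr)\Bigl(\log\bigl(nq\log(nq)\bigr)+C\Bigr)
\leq n\log\bigl(nq\log(nq)\bigr)+Cn .
\]
This is Theorem \ref{th:ab}. The corollary is the case of the covering defined by the surjection $\pi_1(M)\to H_1(M;\bF_q)$.\qed

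\subsection{Proof of Theorem \ref{th:gen}}
For $n,q\geq2$ we have $\log(nq)\leq3\log n\log q$, and $\log\log q\leq\log q$. So Corollary \ref{cor:b1} gives an absolute constant $C_1$ such that
\begin{equation}\label{eq:unif}
\dim H_1(M';\bF_q)\leq k:=n\log_2(C_1n\log n)
\end{equation}
for every prime $q$ and every closed connected $n$-manifold $M'$ satisfying $(\ast)$.

We use two known results.
\begin{itemize}
\item (Cheeger and Gromoll \cite{CG1,CG2}.) The group $\pi_1(M)$ has a normal subgroup $A$ of finite index which is free abelian of rank at most $n$.
\item (Guralnick \cite{Gu}, Lucchini \cite{Lu}.) If every Sylow subgroup of a finite group is generated by $d$ elements, then the group is generated by $d+1$ elements.
\end{itemize}

Let $\Pi$ be a subgroup of $\pi_1(M)$, let $F$ be its image in the finite group $\pi_1(M)/A$, and let $F_q$ be a Sylow $q$-subgroup of $F$. The preimage of $F_q$ in $\pi_1(M)$ has finite index. It is therefore the fundamental group of a closed manifold $M'$ covering $M$. It follows that the largest elementary abelian quotient of $F_q$ is a quotient of $H_1(M';\bF_q)$. By \eqref{eq:unif} and Burnside's basis theorem, $F_q$ is generated by at most $k$ elements. Hence $F$ is generated by at most $k+1$ elements. The kernel $\Pi\cap A$ of $\Pi\to F$ needs at most $n$ more, and $k+n+1\leq n\log_2(4C_1n\log n)$.

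A complete open manifold of nonnegative sectional curvature is homotopy equivalent to its soul \cite{CG2}, a closed manifold of smaller dimension and nonnegative sectional curvature. If the soul has dimension at most $1$, the fundamental group is cyclic. Otherwise the bound just proved applies to the soul.\qed

\section{Some examples}\label{s:ex}

\begin{ex}
For a flat $n$-torus, $H_1(M;\bZ/q)$ has order $q^n$ and $\pi_1(M)$ needs $n$ generators. So the exponent $n$ in Theorem \ref{th:ab} is optimal, and Theorem \ref{th:gen} is optimal up to a factor $(1+o(1))\log_2n$. For large primes the logarithm disappears: Corollary \ref{cor:b1} gives $\dim H_1(M;\bF_q)\leq2n$ whenever $q\geq Cn\log n$.
\end{ex}

\begin{ex}
On a circle, $h_t$ is a number that decreases continuously from $1$ to $0$. Hence
\[
c:=\int_0^\infty(h_t-h_t^2)\,\frac{dt}t>0 ,
\]
and by scaling $c$ does not depend on the length of the circle. On a product of $n$ circles the heat kernel is a product and $h_t$ is diagonal. The integral in Theorem \ref{th:metric}(b) then equals $cn$, however different the lengths are. So the linear dependence on $n$ in that estimate is optimal.
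\end{ex}

\begin{remark}
The factor $n$ inside the logarithm in Theorem \ref{th:ab} enters only through the factor $n$ in Proposition \ref{prop:key}. If that proposition held with $C_0\ve q\,\eS$ on the right, for all $0<\ve\leq1$, the same proofs would give $\eG(n)\leq Cn$. We do not know whether it does.
\end{remark}

\appendix

\section{Heat kernel estimates}\label{s:heat}

In this appendix $M$ is any closed connected $n$-manifold satisfying $(\ast)$, of any volume. Inequalities \eqref{eq:poin} and \eqref{eq:lsi} can be found in \cite[\S4.7, \S5.5]{BGL}. They extend to Lipschitz functions by approximation.

For a smooth function $u$ and $u_s=P_{t-s}u$, Bochner's formula gives
\begin{equation}\label{eq:boch}
\frac d{ds}P_s|du_s|^2=2P_s\bigl(|\nabla^2u_s|^2+\Ric(\nabla u_s,\nabla u_s)\bigr)\geq0 .
\end{equation}
The local Poincar\'e inequalities are
\begin{equation}\label{eq:poin}
2t\,|dP_tu|^2(x)\leq\Var_{x,t}(u)=2\int_0^tP_s|du_s|^2(x)\,ds\leq2t\,P_t|du|^2(x).
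\end{equation}
The local logarithmic Sobolev inequalities, the second for $u>0$, are
\begin{equation}\label{eq:lsi}
\Ent_{x,t}(u^2)\leq4t\,P_t|du|^2(x),\qquad
t\,\frac{|dP_tu|^2(x)}{P_tu(x)}\leq\Ent_{x,t}(u).
\end{equation}
For $p=p_t(x,\cdot)$ and $\ell=\log p$ we have the identities (see \cite{Ni})
\begin{equation}\label{eq:diss}
\begin{split}
-\frac d{dt}\int_Mp\,\ell&=\int_Mp\,|d\ell|^2,\\
\frac d{dt}\int_Mp\,|d\ell|^2&=-2\int_Mp\bigl(|\nabla^2\ell|^2+\Ric(\nabla\ell,\nabla\ell)\bigr).
\end{split}
\end{equation}
The Harnack inequality of Li and Yau \cite{LY} gives, for all $x,y,z\in M$,
\begin{equation}\label{eq:harn}
p_{t/2}(x,z)\leq2^{n/2}e^{\dist(y,z)^2/2t}\,p_t(x,y).
\end{equation}

\begin{lemma}\label{lem:four}
For every $v\in T_xM$ we have $\bE_{x,t}\lan\phi^x_t,v\ran^4\leq C|v|^4/t^2$.
\end{lemma}

\begin{proof}
Let $N=\bE_{x,t}\,e^{\lan\phi^x_t,v\ran}$ and $u=e^{\lan\phi^x_t,v\ran}/N$, so that $P_tu(x)=1$. By \eqref{eq:score} and the second inequality in \eqref{eq:lsi},
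\[
\log N=dP_tu(x)(v)-\Ent_{x,t}(u)\leq|v|\sqrt{\Ent_{x,t}(u)/t}-\Ent_{x,t}(u)\leq\frac{|v|^2}{4t}.
\]
By homogeneity we may assume that $|v|^2=t$. Now apply this bound to $\pm v$ and use $a^4\leq24\cosh a$.
\end{proof}

\begin{lemma}\label{lem:exp}
For all $x$ and $t$ we have $\displaystyle\int_Me^{t|\nabla_y\ell_t(x,y)|^2/4}\,p_t(x,y)\,dy\leq e^n$.
\end{lemma}

\begin{proof}
Fix $z$ and let $\rho=\dist(z,\cdot)$. By Laplacian comparison, $\Delta\rho^2\leq2n$ in the sense of distributions. So for $a>0$ and $4as<1$, the function
\[
(1-4as)^{-n/2}\exp\bigl(a\rho^2/(1-4as)\bigr)
\]
is a supersolution of the heat equation in the time variable $s$. Taking $a=1/4t$ and $s=t/2$, we get
\begin{equation}\label{eq:gauss}
\int_Me^{\dist(z,y)^2/4t}\,p_{t/2}(z,y)\,dy\leq2^{n/2}.
\end{equation}

For fixed $x$ and $y$, consider the probability density
\[
\mu(z)=p_{t/2}(x,z)\,p_{t/2}(z,y)/p_t(x,y).
\]
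Apply the second inequality in \eqref{eq:lsi} at the point $y$ and the time $t/2$ to $u=p_{t/2}(x,\cdot)$, and then use \eqref{eq:harn}. This gives
\[
\frac t2|\nabla_y\ell_t|^2\leq\int_M\mu(z)\log\frac{p_{t/2}(x,z)}{p_t(x,y)}\,dz
\leq\frac n2\log2+\int_M\mu(z)\frac{\dist(y,z)^2}{2t}\,dz .
\]
By Jensen's inequality,
\[
e^{t|\nabla_y\ell_t|^2/4}\leq2^{n/4}\int_M\mu(z)\,e^{\dist(y,z)^2/4t}\,dz .
\]
Multiply by $p_t(x,y)$ and integrate over $y$. By \eqref{eq:gauss} the result is at most $2^{3n/4}\leq e^n$.
\end{proof}

\section{Small values of a function}\label{s:small}

\begin{lemma}\label{lem:small}
Let $u,v$ be smooth complex functions on a closed Riemannian $n$-manifold, let $p=e^\ell$ be a smooth positive function, and let $\eta>0$.

\noindent(a) Pointwise, $\Phi_\eta[u]\leq C\bigl(\Phi_\eta[v]+|du-dv|^2+\eta^{-2}|u-v|^2\bigr)$.

\noindent(b) We have
\[
\int\Phi_\eta[u]\,p\leq C\eta\int|du|\bigl(\sqrt n\,|\nabla^2u|+|d\ell|\,|du|\bigr)\,p .
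\]
\end{lemma}

\begin{proof}
(a) The function $\sqrt{\Phi_\eta[u]}$ is the value of $a^2/\sqrt{a^2+b^2}$ at $(a,b)=(|du|,|u|/\eta)$. This function of $(a,b)$ is $2$-Lipschitz.

(b) The quantity $\Phi_\eta[u]$ increases with $|du|$ and decreases with $|u|$. At each point one of $\operatorname{Re}u$, $\operatorname{Im}u$ carries at least half of $|du|^2$. Hence
\[
\Phi_\eta[u]\leq4\bigl(\Phi_\eta[\operatorname{Re}u]+\Phi_\eta[\operatorname{Im}u]\bigr),
\]
and we may assume that $u$ is real. For $\kappa>0$ set
\[
\rho=\eta\sqrt{|du|^2+\kappa},\qquad T=\rho\arctan(u/\rho).
\]
Then $|d\rho|\leq\eta|\nabla^2u|$ and $|T|\leq2\rho$. Moreover
\[
dT=\frac{\rho^2}{\rho^2+u^2}\,du+\Bigl(\arctan\frac u\rho-\frac{\rho u}{\rho^2+u^2}\Bigr)d\rho ,
\]
and the bracket has absolute value at most $2$. Take the inner product with $du$ and integrate by parts against $p$. This gives
\[
\int\Phi_\eta[u]\,p\leq\int\frac{\rho^2|du|^2}{\rho^2+u^2}\,p
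\leq2\int\rho\,\bigl|\Delta u+\lan d\ell,du\ran\bigr|\,p+2\eta\int|du|\,|\nabla^2u|\,p .
\]
Let $\kappa\to0$ and use $|\Delta u|\leq\sqrt n\,|\nabla^2u|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} R.~J.~Adler, J.~E.~Taylor, \emph{Random Fields and Geometry}, Springer, 2007.

\bibitem{AY} H.~Araki, S.~Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

\bibitem{BGL} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Bam} R.~H.~Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{BBG} P.~B\'erard, G.~Besson, S.~Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. \textbf{4} (1994), 373--398.

\bibitem{CG1} J.~Cheeger, D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.

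\bibitem{CG2} J.~Cheeger, D.~Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem{Gr1} M.~Gromov, \emph{Almost flat manifolds}, J. Differential Geom. \textbf{13} (1978), 231--241.

\bibitem{Gr2} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981), 179--195.

\bibitem{Gu} R.~M.~Guralnick, \emph{On the number of generators of a finite group}, Arch. Math. \textbf{53} (1989), 521--523.

\bibitem{HN} H.-J.~Hein, A.~Naber, \emph{New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. \textbf{67} (2014), 1543--1561.

\bibitem{JB} O.~Johnson, A.~Barron, \emph{Fisher information inequalities and the central limit theorem}, Probab. Theory Related Fields \textbf{129} (2004), 391--409.

\bibitem{KW} V.~Kapovitch, B.~Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

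\bibitem{LY} P.~Li, S.-T.~Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem{Lu} A.~Lucchini, \emph{A bound on the number of generators of a finite group}, Arch. Math. \textbf{53} (1989), 313--317.

\bibitem{Ni} L.~Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. \textbf{14} (2004), 87--100.

\bibitem{N} L.~I.~Nicolaescu, \emph{Random Morse functions and spectral geometry}, arXiv preprint, 2012.

\bibitem{Xu} G.~Xu, \emph{Local estimate of fundamental groups}, Adv. Math. \textbf{352} (2019), 158--230.

\end{thebibliography}

\end{document}
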